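\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scC}{\mathcal{C}}
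\newcommand{\scH}{\mathcal{H}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scT}{\mathcal{T}}
\newcommand{\scX}{\mathcal{X}}
\newcommand{\te}{\tilde{e}}
\newcommand{\tf}{\tilde{f}}

\title{Torsion-Freeness for Spherical Objects in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the objects obtained by iterated twists from a configuration of
2-spherical objects of the shape of an arbitrary graph. We prove that the
dimensions of the morphism spaces between them depend neither on the ground field
nor on the ambient category, and we compute them from Kashiwara's crystal.
Hence the integral Floer cohomology of the corresponding Lagrangian spheres is
torsion-free. We prove the same freeness for spherical objects on families of K3
surfaces in which all line bundles lift. Both results are deduced from the
liftability of rigid objects.
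\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Seidel and Thomas \cite{ST} attached to a spherical object $S$ of a triangulated
category an autoequivalence $T_S$, the algebraic counterpart of a Dehn twist.
Given several spherical objects, the basic invariants of a composition of their
twists are the morphism spaces between the given objects and their images.
For a chain of type $A_n$, Khovanov and Seidel \cite{KS} computed these spaces over
the integers. They are free abelian groups, and their ranks are intersection numbers
of curves on a disk. The ambient category plays no role, since such a chain is
intrinsically formal \cite{ST}. In affine type $A$, Ishii, Ueda, and Uehara
\cite[\S 6]{IUU} proved that spherical objects on the resolution of an
$A_n$-singularity over $\bZ$ have flat cohomology sheaves.

For other graphs both tools are missing. The Artin groups of type $E$ have no
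geometric embedding in a mapping class group \cite{Wa}. Moreover, the vanishing
cycles in the Milnor fiber of a $D_n$-singularity are not formal in characteristic
two \cite{EL}, so that their Floer theory with $\bZ/2$-coefficients is not governed
by the usual zigzag algebra. As far as we know, it has been open outside types $A$
and affine $A$ whether the morphism spaces can have torsion, or can depend on higher
products. We show that neither happens in dimension two.

Let $\Gamma$ be a finite graph without loops, with $a_{ij}$ edges between the
vertices $i$ and $j$. A \emph{$\Gamma$-configuration} over a field $k$ is a
collection of 2-spherical objects $S_i$ in an enhanced triangulated category such
that $\Hom^*(S_i,S_j)\cong k^{a_{ij}}[-1]$ for $i\ne j$. When $\Gamma$ is a tree,
the condition on the degrees can always be arranged by shifting the objects.
For a word $w$ in the letters $i^{\pm1}$, let $T_w$ be the corresponding composition
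of the functors $T_{S_i}^{\pm1}$.

\begin{theorem}\label{th:main}
For a $\Gamma$-configuration over any field, the number
$$
 \dim \Hom^j(S_a,T_wS_b)
$$
depends only on $\Gamma$, $w$, $a$, $b$, and $j$.
Whether $T_wS_b$ is isomorphic to $S_a$ depends only on $\Gamma$, $w$, $a$, and $b$.
\end{theorem}

Theorem \ref{th:crystal} computes these numbers by a recursion in the crystal
$B(\infty)$, which takes the place of the curves on a disk.
In symplectic geometry we obtain the following.

\begin{corollary}\label{cor:floer}
Let $M$ be a four-dimensional Liouville domain with a trivialization of the square of
its canonical bundle. Let $L_1,\dots,L_n$ be graded Lagrangian spheres meeting
transversally in points of Maslov index one. If $L$ and $L'$ are images of two of
these spheres under products of the Dehn twists $\tau_{L_i}^{\pm1}$, then
$HF^*(L,L';\bZ)$ is a free abelian group.
\end{corollary}

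This applies to the plumbing of copies of $T^*S^2$ along any tree, and in particular
to the Milnor fibers of all simple surface singularities. Our method is not limited
to objects obtained by twisting, and it also works on K3 surfaces. Call an object $E$
\emph{rigid} if $\Hom^1(E,E)=0$.

\begin{theorem}\label{th:K3}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field
$k$ and fraction field $K$. Let $\scX\to\Spec R$ be a smooth projective family of K3
surfaces such that $\Pic\scX\to\Pic\scX_k$ is surjective.
\begin{enumerate}
\item Every rigid object of $D^b\coh\scX_k$ extends to a perfect complex on $\scX$,
which is unique up to isomorphism.
\item If $A$ and $E$ are perfect complexes on $\scX$ such that $A_k$ is spherical and
$E_k$ is rigid, then $\Ext^j_{\scX}(A,E)$ is a free $R$-module for every $j$.
\item The extensions of non-isomorphic spherical objects have non-isomorphic
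restrictions to $\scX_K$.
\end{enumerate}
\end{theorem}

A K3 surface of finite height in odd characteristic is the special fiber of such a
family with $K$ of characteristic zero \cite{LM}. Thus all its spherical objects lift
to characteristic zero with no change in the dimensions of their $\Ext$ groups.
Over $\bC$, Liu \cite{Liu} has given an algorithm for the cohomology of spherical
vector bundles. For representations of quivers, an analogous freeness theorem is due
to Crawley-Boevey \cite{CB}.

All three results follow from one criterion, Theorem \ref{th:criterion}: if every
rigid object of the special fiber of a family lifts, then the morphisms from a
spherical object $A$ to a rigid object $E$ form free modules. To prove it, we replace
$E$ by the cone of the evaluation map in the lowest degree. This cone is again rigid,
and its morphisms from $A$ occupy fewer degrees. We lift the cone by the hypothesis
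and recover $E$ from the lift. The cone is not spherical in general, so we have to
work with all rigid objects. In return, no classification of spherical objects is
needed.

We point out two limits of these results. Theorem \ref{th:main} shows that the set of
words fixing every $S_i$ is the same for all $\Gamma$-configurations, but it does not
determine this set. Also, we prove nothing about morphisms between two rigid objects
when neither is spherical.

Notation is fixed in \S\ref{sec:gen}, and two lemmas on rigid objects are given in
\S\ref{sec:rigid}. The criterion is proved in \S\ref{sec:free}. We verify its
hypothesis in \S\ref{sec:lift}, which completes the proof of Theorem \ref{th:K3}.
Theorem \ref{th:main} and Corollary \ref{cor:floer} are proved in
\S\ref{sec:indep}, and \S\ref{sec:crystal} contains the computation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
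\section{Generalities}\label{sec:gen}

We write $\Hom^j(E,F)=\Hom(E,F[j])$, $\Hom^*=\bigoplus_j\Hom^j$, and
$[x]_+=\max(x,0)$. In a triangulated category over a field, $\Hom^*(E,F)$ is always
assumed to be finite-dimensional. Shifts of morphisms are omitted in compositions.

\subsection{Spherical objects}

\begin{definition}
An object $S$ of a $k$-linear triangulated category $\scT$ is \emph{spherical} if
$\Hom^*(S,S)\cong k\oplus k[-2]$ and the composition
\begin{equation}\label{eq:duality}
 \Hom^{2-j}(E,S)\times\Hom^j(S,E)\to\Hom^2(S,S)\cong k
\end{equation}
is a perfect pairing for every $E\in\scT$ and every $j$.
\end{definition}

We refer to \eqref{eq:duality} as \emph{duality}, and denote a generator of
$\Hom^2(S,S)$ by $\omega$. If $\scT$ is enhanced, then
\begin{equation}\label{eq:twist}
\begin{aligned}
 T_SE&=\Cone\bigl(\hom(S,E)\otimes S\to E\bigr),\\
 T_S^{-1}E&=\Cone\bigl(E\to\hom(E,S)^\vee\otimes S\bigr)[-1]
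\end{aligned}
\end{equation}
define mutually inverse autoequivalences \cite{ST}. Here $\hom$ denotes the complex
of morphisms.

\subsection{Configurations}

We need configurations over rings as well as over fields.

\begin{definition}\label{def:conf}
A \emph{$\Gamma$-configuration} over a commutative ring $R$ is a minimal, strictly
unital, $R$-linear $A_\infty$-category $\scA$, with one object $S_i$ for each vertex
of $\Gamma$, such that
\begin{enumerate}
\item $\hom(S_i,S_i)\cong R\oplus R[-2]$, where the first summand is generated by the
identity,
\item $\hom(S_i,S_j)\cong R^{a_{ij}}[-1]$ for $i\ne j$, and
\item the product $\hom^1(S_j,S_i)\otimes\hom^1(S_i,S_j)\to\hom^2(S_i,S_i)$ is a
perfect pairing for $i\ne j$.
\end{enumerate}
We denote the triangulated category of twisted complexes over $\scA$ by $D(\scA)$.
\end{definition}

No condition is imposed on the higher products. A configuration in the sense of the
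introduction gives one in the above sense by taking a minimal model, and the
triangulated subcategory generated by the $S_i$ is then $D(\scA)$; see
\cite[Chapter I]{Se}.

Suppose that $R=k$ is a field. The pairing \eqref{eq:duality} for $S=S_i$ is perfect
when $E$ is a generator, and hence for all $E\in D(\scA)$ by the five lemma. So each
$S_i$ is spherical. The $S_i$ form a simple-minded collection, and therefore their
extension closure $\scH$ is the heart of a bounded $t$-structure on $D(\scA)$. It has
finite length, and its simple objects are the $S_i$ \cite{AN}. Induction on the
length gives
\begin{equation}\label{eq:gldim}
 \Hom^j(M,N)=0\qquad\text{for $M,N\in\scH$ and $j\ge3$.}
\end{equation}

Over any ring, the morphism complexes between twisted complexes are bounded complexes
of finitely generated free modules. Hence the formulas \eqref{eq:twist} define objects
$T_wS_b\in D(\scA)$, and their formation commutes with base change.

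\subsection{Families}

Let $R$ be a discrete valuation ring with residue field $k$ and fraction field $K$.
By a \emph{family} over $R$ we mean the following data:
\begin{itemize}
\item an enhanced $R$-linear triangulated category $\scC$ such that each complex
$\hom(E,F)$ is perfect over $R$, and
\item for $L=k$ and $L=K$, an $L$-linear triangulated category $\scC_L$ and an exact
functor $\scC\to\scC_L$, $E\mapsto E_L$, which induces isomorphisms
$$H^*\bigl(\hom(E,F)\otimes^{\mathbf L}_RL\bigr)\cong\Hom^*(E_L,F_L)$$
compatible with composition.
\end{itemize}
A configuration $\scA$ over $R$ gives a family with $\scC=D(\scA)$ and
$\scC_L=D(\scA\otimes L)$. A smooth projective $R$-scheme $\scX$ gives a family in
which $\scC$ is the category of perfect complexes and $\scC_L=D^b\coh\scX_L$.

An object of $\scC_k$ \emph{lifts} if it is isomorphic to $E_k$ for some $E\in\scC$.
The universal coefficient sequence
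\begin{multline*}
 0\to\Hom^j(E,F)\otimes k\to\Hom^j(E_k,F_k)\\
 \to\operatorname{Tor}_1^R\bigl(\Hom^{j+1}(E,F),k\bigr)\to0
\end{multline*}
and Nakayama's lemma give the following.

\begin{lemma}\label{lem:uct}
Let $E,F\in\scC$.
\begin{enumerate}
\item If $\Hom^j(E_k,F_k)=0$, then $\Hom^j(E,F)=0$ and $\Hom^{j+1}(E,F)$ is free.
\item If $\Hom^{j+1}(E,F)$ is free, then $\Hom^j(E,F)\otimes k\cong\Hom^j(E_k,F_k)$.
In particular, every morphism of degree $j$ from $E_k$ to $F_k$ lifts.
\item If $\Hom^*(E,F)$ is free, then $\dim\Hom^j(E_k,F_k)=\dim\Hom^j(E_K,F_K)$ for
all $j$.
\end{enumerate}
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigid objects}\label{sec:rigid}

This section takes place in a triangulated category over a field. The first lemma is
a form of Mukai's lemma \cite{Mu}. The second is a variant of the fact that semi-twists
preserve rigidity, for which see Casals and Christ \cite[\S 5.1]{CC}. We include the
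short proofs.

Call an exact triangle
$$
 X\xrightarrow{\ \iota\ }E\xrightarrow{\ \pi\ }Y\xrightarrow{\ \delta\ }X[1]
$$
a \emph{Mukai triangle} if $\Hom(X,Y)=0$ and $\Hom^2(Y,X)=0$.

\begin{lemma}\label{lem:mukai}
If the middle term of a Mukai triangle is rigid, then so are $X$ and $Y$.
\end{lemma}

\begin{proof}
Let $\xi\in\Hom^1(X,X)$. Since $\xi\delta\in\Hom^2(Y,X)=0$, we have $\xi=\xi'\iota$
for some $\xi'\in\Hom^1(E,X)$. Now $\iota\xi'\in\Hom^1(E,E)=0$, so that $\iota\xi=0$.
Hence $\xi=\delta\xi''$ for some $\xi''\in\Hom(X,Y)=0$. The assertion for $Y$ follows
by passing to the opposite category.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $S$ be spherical and $E$ be rigid. Then the object $X$ in the triangle
$$
 \Hom(S,E)\otimes S\xrightarrow{\ \mathrm{ev}\ }E\xrightarrow{\ \pi\ }X
 \xrightarrow{\ \delta\ }\Hom(S,E)\otimes S[1]
$$
is rigid. Here only morphisms of degree zero are evaluated.
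\end{lemma}

\begin{proof}
The map $\Hom(S,\mathrm{ev})$ is bijective and $\Hom^1(S,S)=0$, so that
$\Hom(S,X)=0$. Let $\xi\in\Hom^1(X,X)$. The components of $\delta\xi\pi$ are elements
of $\Hom^2(E,S)$. They pair to zero with $\Hom(S,E)$ because
$\pi\circ\mathrm{ev}=0$, and so they vanish by duality. It follows that
$\xi\pi=\pi\eta$ for some $\eta\in\Hom^1(E,E)=0$. Thus $\xi$ factors through
$\delta$, and it vanishes since $\Hom(S,X)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A criterion for freeness}\label{sec:free}

Throughout this section, $\scC$ is a family over a discrete valuation ring $R$.

\begin{theorem}\label{th:criterion}
Assume that every rigid object of $\scC_k$ lifts. Let $A,E\in\scC$ be such that $A_k$
is spherical and $E_k$ is rigid. Then $\Hom^*(A,E)$ is a free $R$-module.
\end{theorem}

The proof is an induction, each step of which has three parts:
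\begin{enumerate}
\item On the special fiber, take the cone $X$ of the evaluation map in the lowest
degree. It is rigid, and so it lifts.
\item The induction hypothesis for the lift of $X$ shows that the connecting morphism
lifts.
\item By the uniqueness of lifts, the resulting triangle contains $E$, and its long
exact sequence gives the freeness.
\end{enumerate}

\subsection{Uniqueness of lifts and duality}

\begin{lemma}\label{lem:unique}
If $E_k$ is rigid and $E_k\cong F_k$, then $E\cong F$.
\end{lemma}

\begin{proof}
Since $\Hom^1(E_k,F_k)=0$, an isomorphism $E_k\to F_k$ lifts by Lemma \ref{lem:uct}.
The cone $C$ of the lift satisfies $C_k=0$. Then $\Hom(C,C)=0$ by Lemma
\ref{lem:uct}(i), so that $C=0$.
\end{proof}

\begin{lemma}\label{lem:dual}
Assume that $A_k$ is spherical. Then $\Hom^*(A,A)\cong R\oplus R[-2]$. If $F\in\scC$
and $\Hom^*(A,F)$ is free, then $\Hom^*(F,A)$ is free.
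\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem:uct}. It gives a morphism
$\hom(A,A)\to R[-2]$ in the derived category of $R$ which is an isomorphism on $H^2$.
Together with the composition, this defines a morphism of perfect complexes
$$
 \hom(F,A)\to\mathbf R\!\Hom_R\bigl(\hom(A,F),R\bigr)[-2].
$$
Its reduction to $k$ is an isomorphism by duality. Hence it is an isomorphism, and the
second assertion follows.
\end{proof}

\subsection{The proof of the criterion}

Put $V^j=\Hom^j(A_k,E_k)$ and $V=\bigoplus_jV^j$. If $V$ is zero or concentrated in
one degree, then $\Hom^*(A,E)$ is free by Lemma \ref{lem:uct}(i). In general, let
$\ell$ be the difference between the highest and the lowest degree of $V$. We use
induction on the pair $(\ell,\dim V)$ in the lexicographic order. Assume that
$\ell\ge1$, and shift $E$ so that the lowest degree of $V$ is zero.

\medskip\noindent
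\emph{The case where $gf\ne0$ for some $f:A_k\to E_k$ and $g:E_k\to A_k$.}
Since $\End(A_k)=k$, we have $E_k\cong A_k\oplus X$ for some $X$. This object is
rigid, so it has a lift $F$, and $E\cong A\oplus F$ by Lemma \ref{lem:unique}. The
induction hypothesis applies to $F$, and $\Hom^*(A,A)$ is free by Lemma
\ref{lem:dual}.

\medskip\noindent
\emph{The case where $gf=0$ for all such $f$ and $g$.}
By duality, $f\omega=0$ in $V^2$ for every $f\in V^0$. Put $b=\dim V^0$ and form the
triangle
$$
 A_k^{\oplus b}\xrightarrow{\ \mathrm{ev}\ }E_k\to X
 \xrightarrow{\ \delta\ }A_k^{\oplus b}[1].
$$
The map $\Hom^j(A_k,\mathrm{ev})$ is bijective for $j=0$ and zero for $j=2$. Hence
$$
 \Hom^j(A_k,X)=0\quad(j\le0),\qquad \Hom^j(A_k,X)\cong V^j\quad(j\ge2),
$$
and there is an exact sequence
\begin{equation}\label{eq:degone}
 0\to V^1\to\Hom^1(A_k,X)\xrightarrow{\ \delta\ }
 \Hom^2(A_k,A_k^{\oplus b})\to0 .
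\end{equation}
In particular, $\Hom^*(A_k,X)$ lies in degrees $1,\dots,\ell$.

By Lemma \ref{lem:cone}, $X$ is rigid. Let $F$ be a lift of $X$. The induction
hypothesis shows that $\Hom^*(A,F)$ is free, and so is $\Hom^*(F,A)$ by Lemma
\ref{lem:dual}. Therefore $\delta$ lifts to a morphism
$\tilde\delta:F\to A^{\oplus b}[1]$. The object $\Cone(\tilde\delta)[-1]$ is a lift of
$E_k$, so it is isomorphic to $E$ by Lemma \ref{lem:unique}. We obtain a triangle
$$
 A^{\oplus b}\to E\to F\xrightarrow{\ \tilde\delta\ }A^{\oplus b}[1]
$$
in $\scC$.

Apply $\Hom^*(A,-)$. As $\Hom^j(A,F)=0$ for $j\le0$, we have $\Hom^j(A,E)=0$ for
$j<0$ and $\Hom^0(A,E)\cong R^b$. The map
$$
 \tilde\delta:\Hom^1(A,F)\to\Hom^2(A,A^{\oplus b})
$$
reduces to the surjection in \eqref{eq:degone}, and so it is surjective. Consequently
$\Hom^j(A,E)$ injects into the free module $\Hom^j(A,F)$ for every $j\ge1$. This
completes the proof of Theorem \ref{th:criterion}. \qed

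\subsection{Spherical objects with the same generic fiber}

\begin{corollary}\label{cor:separated}
Assume that every rigid object of $\scC_k$ lifts. If $A_k$ and $B_k$ are spherical,
then $A_k\cong B_k$ if and only if $A_K\cong B_K$.
\end{corollary}

\begin{proof}
The ``only if'' part is Lemma \ref{lem:unique}. Suppose that $A_K\cong B_K$. By
Theorem \ref{th:criterion}, $\Hom^*(A,B)$ is free, and $\Hom(A,B)$ has rank one. Let
$f$ be a generator and put $C=\Cone(f)$. Then $f_K$ is an isomorphism and $f_k$ spans
$\Hom(A_k,B_k)$. Thus $C_K=0$, and $C_k$ is rigid by Lemma \ref{lem:cone}. The module
$\Hom^*(A,C)$ is torsion, and it is free by Theorem \ref{th:criterion}. Hence it is
zero.

It follows that $f_k\omega\ne0$. By duality, $gf_k\ne0$ for some $g:B_k\to A_k$, so
that $A_k$ is a direct summand of $B_k$. Since $\End(B_k)=k$, we get $A_k\cong B_k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
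\section{Lifting rigid objects}\label{sec:lift}

We now verify the hypothesis of Theorem \ref{th:criterion} for our two kinds of
families. In both cases, a rigid object is broken up by Mukai triangles into direct
sums of spherical objects of the heart. The technique of lifting a complex through its
cohomology objects is used for the resolutions of $A_n$-singularities in
\cite[\S 6]{IUU}, where it relies on the description of those objects in \cite{IU}.

\subsection{Reduction to the heart}

\begin{lemma}\label{lem:extension}
Let $X\to E\to Y\to X[1]$ be a Mukai triangle in $\scC_k$. If $X$ and $Y$ lift, then
$E$ lifts.
\end{lemma}

\begin{proof}
Since $\Hom^2(Y,X)=0$, the morphism $Y\to X[1]$ lifts by Lemma \ref{lem:uct}. The
shifted cone of the lift is a lift of $E$.
\end{proof}

\begin{lemma}\label{lem:heart}
Let $\scH$ be the heart of a bounded $t$-structure satisfying \eqref{eq:gldim}.
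\begin{enumerate}
\item All truncations of a rigid object are rigid. In particular, its cohomology
objects are rigid.
\item Suppose that $\scH\subset\scC_k$. If every rigid object of $\scH$ lifts, then
every rigid object of $\scC_k$ lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Hom(\tau_{\le j}E,\tau_{>j}E)=0$. For $l\le j<m$, the group
$$\Hom^2\bigl(H^m(E)[-m],H^l(E)[-l]\bigr)=\Hom^{2+m-l}\bigl(H^m(E),H^l(E)\bigr)$$
vanishes by \eqref{eq:gldim}, so that $\Hom^2(\tau_{>j}E,\tau_{\le j}E)=0$. Thus
truncation triangles are Mukai triangles. Now (i) follows from Lemma \ref{lem:mukai}.
Part (ii) follows from Lemma \ref{lem:extension} by induction on the number of non-zero
cohomology objects.
\end{proof}

\subsection{Configurations}

Let $\scH$ be the heart attached to a configuration over a field. For $M\in\scH$, put
\begin{align*}
 \rad_iM&=\ker\bigl(M\twoheadrightarrow\Hom(M,S_i)^\vee\otimes S_i\bigr),\\
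 \soc_iM&=\Hom(S_i,M)\otimes S_i\subset M .
\end{align*}
Since $\Hom^1(S_i,S_i)=0$, we have $\Hom(\rad_iM,S_i)=0$ and
$\Hom(S_i,M/\soc_iM)=0$. By duality, both
\begin{equation}\label{eq:radsoc}
 \rad_iM\to M\to M/\rad_iM\qquad\text{and}\qquad \soc_iM\to M\to M/\soc_iM
\end{equation}
are Mukai triangles.

\begin{proposition}\label{prop:conf}
If $\scA$ is a $\Gamma$-configuration over a discrete valuation ring, then every rigid
object of $D(\scA\otimes k)$ lifts.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:heart}, it suffices to lift a non-zero rigid object $M\in\scH$.
Choose $i$ with $\Hom(M,S_i)\ne0$. Then $\rad_iM$ is rigid by Lemma \ref{lem:mukai},
and it lifts by induction on the length. The quotient is a direct sum of copies of
$S_i$, which lifts as well. Lemma \ref{lem:extension} finishes the proof.
\end{proof}

\subsection{K3 surfaces}

\begin{proposition}\label{prop:K3}
In the situation of Theorem \ref{th:K3}, every rigid object of $D^b\coh\scX_k$ lifts.
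\end{proposition}

\begin{proof}
The heart $\coh\scX_k$ satisfies \eqref{eq:gldim}, so it suffices to lift a non-zero
rigid sheaf $F$. By Serre duality, any subsheaf $F'$ with $\Hom(F',F/F')=0$ gives a
Mukai triangle. Fix a polarization. We apply Lemmas \ref{lem:mukai} and
\ref{lem:extension} to the steps of the torsion filtration, and then to those of the
Harder--Narasimhan filtration. This reduces us to the case where $F$ is Gieseker
semistable.

The semistable sheaves with the same reduced Hilbert polynomial as $F$ form an abelian
category of finite length, and we use induction on the length of $F$ in it. Let $G$ be
a simple subobject of $F$, and let $F'\subset F$ be the largest subobject all of whose
composition factors are isomorphic to $G$. Then $\Hom(F',F/F')=0$. If $F'\ne F$, the
same two lemmas and the induction hypothesis show that $F$ lifts.

Suppose that $F'=F$ has length $r$. Then
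$$
 r^2\chi(G,G)=\chi(F,F)=2\dim\End(F)>0 .
$$
The number $\chi(G,G)=2-\dim\Ext^1(G,G)$ is even by the Riemann--Roch formula. Hence
$\Ext^1(G,G)=0$ and $F\cong G^{\oplus r}$.

It remains to lift $G$. Let $\mathfrak m$ be the maximal ideal of $R$, and let $G_n$ be
a flat extension of $G$ over $R/\mathfrak m^{n+1}$. The obstruction to extending $G_n$
to the next order lies in $\Ext^2(G,G)$. Its trace in $H^2(\scO_{\scX_k})$ is the
obstruction to extending $\det G_n$; see \cite{LO} for this statement in the
generality needed here. The trace map is bijective, because it is Serre dual to
$k\xrightarrow{\sim}\End(G)$. Since $H^1(\scO_{\scX_k})=0$, the line bundle $\det G_n$
is the only extension of $\det G$. By our assumption, it is therefore the restriction
of a line bundle on $\scX$, and the obstruction vanishes. Grothendieck's existence
theorem now gives an $R$-flat coherent sheaf on $\scX$ extending $G$. It is a perfect
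complex since $\scX$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:K3}]
Part (i) is Proposition \ref{prop:K3} together with Lemma \ref{lem:unique}. Parts (ii)
and (iii) then follow from Theorem \ref{th:criterion} and Corollary
\ref{cor:separated}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Independence of the field and of the category}\label{sec:indep}

\subsection{The proof of Theorem \ref{th:main}}

Say that two $\Gamma$-configurations, possibly over different fields, are
\emph{alike} if they give the same numbers $\dim\Hom^j(S_a,T_wS_b)$ and the same set of
triples $(w,a,b)$ with $T_wS_b\cong S_a$. We use two facts.

First, a configuration and its extension to a larger field are alike. This is clear
for the dimensions. If $S_a$ and $T_wS_b$ become isomorphic, then $\Hom(S_a,T_wS_b)$
is one-dimensional, and the cone of a generator vanishes because it does so after the
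extension.

Second, the two fibers of a configuration over a discrete valuation ring are alike.
Indeed, $S_a$ and $T_wS_b$ are defined over the ring and have spherical special
fibers. So Proposition \ref{prop:conf} allows us to apply Theorem \ref{th:criterion}
and Corollary \ref{cor:separated}.

Let $\scA$ be a configuration over a field $k$, with operations $m_d$. We connect it to
a fixed configuration in three steps.

\medskip\noindent
\textbf{Step 1.} \emph{Removing the higher products.}
The operations $t^{d-2}m_d$ define a configuration over the local ring $k[t]_{(t)}$.
Multiplying the morphisms of degree $j$ by $t^j$ identifies its generic fiber with
$\scA\otimes k(t)$. Its special fiber has $m_d=0$ for $d\ge3$. So we may assume that
$\scA$ has no higher products.

\medskip\noindent
\textbf{Step 2.} \emph{Normalizing the pairings.}
Choose bases of the morphism spaces. Then $\scA$ is determined by the invertible
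matrices $B_{ij}$ of the pairings in Definition \ref{def:conf}(iii), one for each
ordered pair $i\ne j$. Any choice of these matrices defines an associative product,
since there are no morphisms of degree at least three. The matrices
$$(1-t)B_{ij}+t\cdot\mathrm{Id}$$
thus define configurations over $k[t]_{(t)}$ and over $k[t]_{(t-1)}$ with the same
generic fiber. So we may assume that all $B_{ij}$ are identity matrices.

\medskip\noindent
\textbf{Step 3.} \emph{Changing the characteristic.}
Now $\scA=\scA_0\otimes k$ for a configuration $\scA_0$ over $\bZ$ which depends only
on $\Gamma$. We may replace $k$ by its prime field. Finally, $\scA_0\otimes\bF_p$ and
$\scA_0\otimes\bQ$ are the two fibers of $\scA_0\otimes\bZ_{(p)}$. Hence every
$\Gamma$-configuration and $\scA_0\otimes\bQ$ are alike. \qed

\subsection{The proof of Corollary \ref{cor:floer}}

Let $\Gamma$ be the graph with $a_{ij}=|L_i\cap L_j|$, and consider the Fukaya
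category of $M$ over a field $k$ \cite{Se}. We have
$HF^*(L_i,L_i;k)\cong H^*(S^2;k)$. For $i\ne j$, the Floer complex of $L_i$ and $L_j$
is concentrated in degree one. Poincar\'e duality in Floer cohomology shows that the
$L_i$ are spherical, so they form a $\Gamma$-configuration.

By \cite[Corollary 17.17]{Se}, the image of a closed exact Lagrangian brane under
$\tau_{L_i}$ is isomorphic to its image under $T_{L_i}$ in the derived Fukaya category.
Hence $L\cong T_wL_a$ and $L'\cong T_{w'}L_b$, for words and indices which do not
depend on $k$, and
$$
 HF^j(L,L';k)\cong\Hom^j(L_a,T_{w^{-1}w'}L_b).
$$
By Theorem \ref{th:main}, this has the same dimension for $k=\bQ$ and for every
$k=\bF_p$. The integral Floer complex is a finitely generated complex of free abelian
groups, so its cohomology has no torsion. \qed

\begin{remark}
The condition on the degrees cannot be dropped when $\Gamma$ has cycles. Take the
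$\bZ$-linear category with three objects $S_1,S_2,S_3$ in which $\hom(S_i,S_j)$ is
$\bZ$ in degree zero for $i\le j$ and vanishes for $i>j$, and in which the composition
$S_1\to S_2\to S_3$ is multiplication by an integer $N\ge2$. Form its trivial extension
by the dual bimodule placed in degree two. Over every field the $S_i$ are spherical,
and $\Hom^*(S_i,S_j)$ is one-dimensional for $i\ne j$. However,
$\Hom^*(S_1,T_{S_2}S_3)\cong\bZ/N$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Computing the dimensions}\label{sec:crystal}

By Theorem \ref{th:main}, it is enough to compute in one configuration. We choose the
vertex simple modules over the 2-Calabi--Yau completion \cite{Ke} of the complex path
algebra of an orientation of $\Gamma$. Then $\scH$ is the category of nilpotent
finite-dimensional modules over the preprojective algebra of $\Gamma$.

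\subsection{Rigid modules and the crystal}

Let $B(\infty)$ be Kashiwara's crystal for the Cartan matrix
$(2\delta_{ij}-a_{ij})$, with highest weight element $1$ and simple coroots $h_i$. We
write $\varepsilon_i,\te_i,\tf_i$ for its structure maps,
$\varepsilon_i^*,\te_i^*,\tf_i^*$ for their conjugates under Kashiwara's involution,
and $\te_i^{\max}b=\te_i^{\varepsilon_i(b)}b$.

Kashiwara and Saito \cite{KaSa} identify $B(\infty)$ with the set of irreducible
components of the varieties of nilpotent modules. For a general module $M$ in the
component $b$, we have
$$
 \varepsilon_i(b)=\dim\Hom(M,S_i),\quad
 \varepsilon_i^*(b)=\dim\Hom(S_i,M),\quad
 \langle h_i,\wt b\rangle=-\chi(S_i,M).
$$
Moreover, $\rad_iM$ lies in the component $\te_i^{\max}b$, and $M/\soc_iM$ lies in the
component $(\te_i^*)^{\max}b$.

A rigid module $M$ has an open orbit. It therefore lies in a unique component $b(M)$,
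and it is a general point of that component. The outer terms in \eqref{eq:radsoc} are
rigid as well, so that
\begin{equation}\label{eq:crystal}
 b(\rad_iM)=\te_i^{\max}b(M),\qquad b(M/\soc_iM)=(\te_i^*)^{\max}b(M).
\end{equation}
For a rigid object $E$, Lemma \ref{lem:heart}(i) allows us to put $b_j(E)=b(H^j(E))$.

\begin{theorem}\label{th:crystal}
Let $E$ be a rigid object and $i$ be a vertex. Put
$$
 b_j=b_j(E),\quad p_j=\varepsilon_i^*(b_j),\quad q_j=\varepsilon_i(b_j),\quad
 x_j=p_j+q_j+\langle h_i,\wt b_j\rangle .
$$
\begin{enumerate}
\item We have
$$
 \dim\Hom^j(S_i,E)=[p_j-q_{j-1}]_+ + x_{j-1} + [q_{j-2}-p_{j-1}]_+ .
$$
\item Put $b_j^\circ=\te_i^{\max}b_j$ and $c_j=\varepsilon_i^*(b_j^\circ)$. Then
$$
 b_j(T_{S_i}E)=
 \tf_i^{\,\max(c_j,\,q_{j-1})+\langle h_i,\wt b_j^\circ\rangle}\,
 (\te_i^*)^{[c_j-q_{j-1}]_+}\,b_j^\circ .
$$
\item The element $b_j(T_{S_i}^{-1}E)$ is given by the rule in {\rm(ii)}, with starred
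and unstarred maps exchanged and with $j-1$ replaced by $j+1$.
\end{enumerate}
\end{theorem}

We have $b_0(S_a)=\tf_a1$ and $b_j(S_a)=1$ for $j\ne0$. So these rules determine all the
numbers in Theorem \ref{th:main}. When $q_j=q_{j-1}=0$, the rule (ii) is Saito's
reflection. In finite type, Park \cite{Pa} has used Saito's reflections to define a
braid group action on sequences of elements of $B(\infty)$, and (ii) should be compared
with his formula. We do not use his results.

\subsection{General position lemma}

Write $S=S_i$, fix $j$, and put $M=H^j(E)$ and $L=H^{j-1}(E)$. The object
$F=(\tau_{\ge j-1}\tau_{\le j}E)[j]$ is rigid by Lemma \ref{lem:heart}(i), and it fits
into a triangle
$$
 L[1]\to F\to M\xrightarrow{\ e\ }L[2].
$$
Consider the pairing
$$
 \beta:\Hom(S,M)\times\Hom(L,S)\to\Hom^2(S,S),\qquad\beta(f,g')=g'ef,
$$
and the following subspaces of $\Hom(S,M)$:
\begin{align*}
 U&=\{f\mid ef=0\},\\
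 U_0&=\{f\mid gf=0\text{ for all }g\in\Hom(M,S)\}=\Hom(S,\rad_iM).
\end{align*}
By duality, $U$ is the left kernel of $\beta$. By \eqref{eq:crystal}, $\dim U_0=c_j$.

\begin{lemma}\label{lem:position}
The pairing $\beta$ has rank $\min(p_j,q_{j-1})$, and
$$\dim(U\cap U_0)=[c_j-q_{j-1}]_+ .$$
\end{lemma}

\begin{proof}
We first show that there are no $0\ne f\in U$, $0\ne g'\in\Hom(L,S)$, and
$g\in\Hom(M,S)$ such that
\begin{equation}\label{eq:triple}
 g'e=\omega g,\qquad\text{and either $g=0$ or $f\in U_0$.}
\end{equation}
Suppose that they exist, and lift $f$ to $\hat f:S\to F$. We claim that
$\hat f\omega g=0$. This is clear if $g=0$. If $f\in U_0$, then $h\hat f=0$ for every
$h:F\to S$, since $h$ factors through $M$. Hence $\hat f\omega=0$ by duality, which
proves the claim.

Thus $\hat fg'e=0$, and the morphism $\hat fg':L[1]\to F[1]$ extends to a morphism
$F\to F[1]$. On $H^{-1}$, the extension induces $fg':L\to M$. This map is non-zero,
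because $g'$ is surjective and $f$ is injective. This contradicts the rigidity of $F$.

If both kernels of $\beta$ were non-zero, we could satisfy \eqref{eq:triple} with
$g=0$, since an element $g'$ of the right kernel has $g'e=0$ by duality. So $\beta$ has
maximal rank, and $\dim U=[p_j-q_{j-1}]_+$.

Next suppose that $U+U_0\ne\Hom(S,M)$. Choose a non-zero linear form $\lambda$ vanishing
on $U+U_0$. Since it vanishes on $U_0$, there is $g$ with $\lambda(f)=gf$ for all $f$.
Since it vanishes on $U$, there is $g'\ne0$ with $\lambda(f)\omega=g'ef$ for all $f$.
Duality gives $g'e=\omega g$, and so $U\cap U_0=0$ by the first paragraph. In either
case,
$$
 \dim(U\cap U_0)=[\dim U+c_j-p_j]_+=[c_j-\min(p_j,q_{j-1})]_+ .
$$
This equals $[c_j-q_{j-1}]_+$ because $c_j\le p_j$.
\end{proof}

\subsection{The proof of Theorem \ref{th:crystal}}

The truncations of $E$ give a spectral sequence
$$
 E_2^{a,l}=\Hom^a(S,H^l(E))\Longrightarrow\Hom^{a+l}(S,E).
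$$
Its terms for $a=0,1,2$ have dimensions $p_l,x_l,q_l$, and the others vanish. The only
differentials are $d_2:E_2^{0,l}\to E_2^{2,l-1}$. For $l=j$, this is composition with
$e$ up to sign, which has rank $\min(p_j,q_{j-1})$ by Lemma \ref{lem:position}. This
proves (i).

The image of $\Hom^j(S,E)\to\Hom(S,M)$ is $U$. Put $N=H^j(T_SE)$. The cohomology
sequence of \eqref{eq:twist}, together with (i), gives an exact sequence
\begin{equation}\label{eq:MN}
 0\to U\otimes S\to M\to N\to S^{\oplus r}\to0,\qquad r=x_j+[q_{j-1}-p_j]_+ .
\end{equation}
The image of $\rad_iM$ in $N$ has no quotient isomorphic to $S$, and the quotient of
$N$ by it is a direct sum of copies of $S$. Hence
$$
 \rad_iN\cong\rad_iM\big/\bigl((U\cap U_0)\otimes S\bigr).
$$
Put $s=\dim(U\cap U_0)=[c_j-q_{j-1}]_+$. The modules $\rad_iM$ and $\rad_iN$ are rigid.
Their submodules $\soc_i$ have lengths $c_j$ and $c_j-s$, and the two quotients are
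isomorphic. By \eqref{eq:crystal},
$$
 b(\rad_iN)=(\te_i^*)^s\,b_j^\circ .
$$

Also by \eqref{eq:crystal}, $b(N)=\tf_i^{\,q'}b(\rad_iN)$, where $q'$ is the length of
$N/\rad_iN$. Counting lengths in \eqref{eq:MN}, we find
\begin{align*}
 q'&=q_j+s+r-\dim U\\
   &=q_j+s+x_j+q_{j-1}-p_j\\
   &=s+q_{j-1}+2q_j+\langle h_i,\wt b_j\rangle\\
   &=\max(c_j,q_{j-1})+\langle h_i,\wt b_j^\circ\rangle .
\end{align*}
This proves (ii). Part (iii) follows by the same argument in the opposite category,
which exchanges the two formulas in \eqref{eq:twist} and the two in
\eqref{eq:crystal}, and reverses the degrees. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
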